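\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage{cite}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\aent}[1]{\overline{\Gamma}^{*}_{#1}}
\newcommand{\lin}[1]{\Gamma^{\mathrm{lin}}_{#1}}
\newcommand{\Fq}{\mathbb{F}_q}

\title{The Almost-Entropic Region Is Not Semialgebraic\\
for $n\ge 9$ Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\ge9$, we prove that the closure of the entropy region of $n$
random variables is not semialgebraic. Thus no finite system of polynomial
inequalities describes it, which answers a question of G\'omez, Mej\'ia, and
Montoya in this range. We exactly determine a planar projection of a section
of the nine-variable region and find a polygon with infinitely many corners.
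Linear random variables over any finite field attain every corner. The
converse unrolls a three-state cycle into a long chain of conditional copies
and bounds an entropy loss by induction along the chain. The same polygon
shows that the linear rank inequalities on $n\ge9$ variables are not finitely
generated, answering a question of Dougherty, Freiling, and Zeger.
\end{abstract}

\section{Introduction}\label{sec:intro}
The joint entropies of \(n\) finite random variables form a vector with
\(2^n-1\) coordinates. The closure \(\aent n\) of the set of these vectors,
called the almost-entropic region, is a convex cone~\cite{zhangyeung1997}.
It determines which information inequalities are valid, and its description
is closely tied to network coding capacity~\cite{changrant2008dualities}.
Shannon's inequalities describe it for \(n\le3\). Zhang and
Yeung~\cite{zhangyeung1998} showed that they do not suffice for \(n=4\), and
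Mat\'u\v{s}~\cite{matus2007} proved that no finite list of linear
inequalities suffices for any \(n\ge4\).

A cone that is not polyhedral may still have a short nonlinear description.
Chan and Grant~\cite{changrant2008nonlinear}, for example, derived a
quadratic information inequality from an infinite series of Mat\'u\v{s}.
G\'omez, Mej\'ia, and Montoya~\cite{gmm2017} asked whether \(\aent n\) is
semialgebraic, that is, a finite Boolean combination of polynomial
inequalities, and gave evidence that it is not; see
also~\cite{csirmaz2025}. The entropy region itself has discrete features
already for \(n=3\)~\cite{zhangyeung1997}, but these disappear in the
closure. Yashfe~\cite{yashfe2025} proved that membership in \(\aent n\) is
undecidable when \(n\) is part of the input, which does not exclude a finite
description for each fixed \(n\).

A parallel question concerns the dimensions of sums of \(n\) subspaces. The
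resulting cone is polyhedral for \(n=4\)~\cite{hrsv2000} and
\(n=5\)~\cite{dfz2009}, and Kinser~\cite{kinser2011} found a new inequality
for each larger \(n\). Dougherty, Freiling, and Zeger~\cite{dfz2009} asked
whether finitely many linear rank inequalities suffice for each fixed \(n\).
We know of no earlier negative answer to either question, for any \(n\).

We answer both questions in the negative for every \(n\ge9\). We impose a
few linear constraints on the entropies of nine variables and find the exact
tradeoff between two further linear functionals. Its boundary has a corner
at \(\bigl(\ell,\binom{\ell+1}{2}\bigr)\) for every integer \(\ell\ge0\).
The integers can therefore be defined from \(\aent9\). This excludes
polynomial descriptions, and also finite descriptions that use logarithms
and exponentials.

The method follows Tian's converse for exact-repair regenerating
codes~\cite{tian2026}. That proof conditions on a family of conditional
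copies, bounds the information they jointly reveal, and obtains by induction
a series of inequalities with binomial coefficients, each attained by linear
codes. There, the number of tight inequalities is limited by the number of
storage nodes. Our cyclic configuration keeps every member of the series
tight with only nine variables. Conditional copies originate
in~\cite{zhangyeung1998} and were formalized in~\cite{dfz2011copy}. The
coefficients \(1,r,\binom r2\) also occur in the series
of~\cite{matus2007}. An outer bound of that shape is compatible with a
smooth boundary, so the matching construction is essential to our
conclusion.

\section{Notation and Achievability}\label{sec:model}
\subsection{Problem Definition and Notation}
All random variables have finite alphabets. The entropy vector of
\((V_1,\ldots,V_n)\) lists \(H((V_i)_{i\in J})\) over the nonempty sets
\(J\subseteq\{1,\ldots,n\}\). We regard conditional entropies and mutual
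informations as linear functionals on \(\mathbb R^{2^n-1}\), so they are
defined at every point of \(\aent n\).

Suppose each \(V_i\) is a linear function of one uniform vector over
\(\Fq\). In units of \(\log q\), the entropy vector is then the rank function
of a family of \(n\) subspaces, and every such rank function arises in this
way. Let \(\lin n(q)\) be the closed convex cone generated by these rank
functions, and let \(\lin n\) be the closed convex cone generated by all the
\(\lin n(q)\). Then
\[
 \lin n(q)\subseteq\lin n\subseteq\aent n .
\]
A linear rank inequality is a homogeneous linear inequality valid on
\(\lin n\).

Name the nine variables \(A_i,B_i,C_i\) for \(i\in\{0,1,2\}\), and write
\(W_i=(A_i,B_i)\). Subscripts on these variables, and on \(D_i\) below, are
always read modulo \(3\). We view \(W_i\) as a state with two parts and
\(C_i\) as an input that moves \(W_i\) to \(W_{i+1}\). Define
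\begin{equation}\label{eq:E}
\begin{aligned}
 E=\sum_{i=0}^{2}\Bigl[\,&H(W_{i+1}\mid W_i,C_i)
      +I(C_{i+1};W_i,C_i,W_{i+1})\\
   &+H(A_{i+2}\mid A_i,C_i,C_{i+1})
    +H(B_{i+2}\mid B_i,C_i,C_{i+1})\Bigr].
\end{aligned}
\end{equation}
Every term is nonnegative. When \(E=0\), each transition is deterministic
given its input, each input is independent of the preceding transition, and
the two parts of the state evolve separately over two transitions.

The remaining functionals are
\begin{align}
 M&=H(W_0),\label{eq:M}\\
 L&=H(W_0\mid C_0)-H(W_1\mid C_0)
     -I(A_0;B_0\mid C_0)-I(A_1;B_1\mid C_0),\label{eq:L}\\
 D_i&=H(A_i\mid B_i,W_{i+1},C_i)+H(B_i\mid A_i,W_{i+1},C_i).\label{eq:D}
\end{align}
Thus \(M\) is the size of the initial state. The quantity \(L\) is the
entropy lost in the first transition, less a penalty for dependence between
the parts. The quantity \(D_i\) measures how far either part alone falls
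short of restoring what transition \(i\) loses. For a set
\(K\subseteq\mathbb R^{2^9-1}\), define the tradeoff region
\begin{equation}\label{eq:R}
 \mathcal R(K)=\bigl\{(L(h),M(h)):\ h\in K,\ E(h)=0,\ L(h)\ge0,\
                D_i(h)\le1\text{ for }i=0,1,2\bigr\}.
\end{equation}

\subsection{The Triangular-Array Inner Bound}\label{subsec:inner}
Fix a field \(\Fq\) and an integer \(\ell\ge1\), and measure entropy in
units of \(\log q\). Let \(\mathcal V\) be the space of triangular arrays
\(w=(w_{m,j})_{1\le j\le m\le\ell}\) over \(\Fq\). Entries in rows
\(m>\ell\) are read as zero. Define \(T:\mathcal V\to\mathcal V\) by
\begin{equation}\label{eq:T}
 (Tw)_{m,j}=w_{m+1,j+1}+(-1)^j\,w_{m+1,j}.
\end{equation}
We use three properties of this map.
\begin{enumerate}
\item[(a)] Applying \eqref{eq:T} twice cancels the middle terms, so
\((T^2w)_{m,j}=w_{m+2,j+2}+w_{m+2,j}\). Hence the odd columns of \(T^2w\)
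depend only on the odd columns of \(w\), and likewise for the even columns.
\item[(b)] Given row \(m\) of \(Tw\), with \(1\le m<\ell\), any one entry
of row \(m+1\) of \(w\) may be chosen freely and determines that row. Row
\(1\) of \(w\) does not affect \(Tw\). Thus \(\ker T\) has one free symbol
in each row, and any entry of the row determines that symbol.
\item[(c)] By (b), the kernel has dimension \(\ell\). The image of \(T\) is
therefore the full space of arrays whose last row is zero.
\end{enumerate}

Let \(W_0,W_1,W_2\) be independent and uniform on \(\mathcal V\). Let
\(A_i\) consist of the odd columns of \(W_i\), let \(B_i\) consist of its
even columns, and set
\[
 C_i=W_{i+1}-TW_i .
\]
Figure~\ref{fig:array} illustrates the construction.

\begin{figure}[tb!]
\centering
\begin{tikzpicture}[x=1.1cm,y=.7cm,font=\small,>=latex]
  \foreach \m/\j in {1/1,2/1,3/1,4/1,3/3,4/3}{
    \filldraw[fill=blue!12,draw=black!45]
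      ({\j-.5},{-\m-.5}) rectangle ({\j+.5},{-\m+.5});
    \node at (\j,-\m) {\(w_{\m,\j}\)};
  }
  \foreach \m/\j in {2/2,3/2,4/2,4/4}{
    \draw[black!45] ({\j-.5},{-\m-.5}) rectangle ({\j+.5},{-\m+.5});
    \node at (\j,-\m) {\(w_{\m,\j}\)};
  }
  \node[draw,rounded corners=2pt] (s0) at (8,-1) {\(W_0\)};
  \node[draw,rounded corners=2pt] (s1) at (9.4,-3.8) {\(W_1\)};
  \node[draw,rounded corners=2pt] (s2) at (6.6,-3.8) {\(W_2\)};
  \draw[->,thick] (s0) -- node[above right] {\(C_0\)} (s1);
  \draw[->,thick] (s1) -- node[below] {\(C_1\)} (s2);
  \draw[->,thick] (s2) -- node[above left] {\(C_2\)} (s0);
\end{tikzpicture}
\caption{Left: one state for \(\ell=4\). The shaded columns form \(A_i\) and
the others form \(B_i\). Only the first row has no entry in \(B_i\). Right:
the three states, related by \(W_{i+1}=TW_i+C_i\).}
\label{fig:array}
\end{figure}

For each \(i\), the triple \((W_i,C_i,C_{i+1})\) is an invertible linear
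function of \((W_0,W_1,W_2)\), so its members are independent and uniform.
Since \(W_{i+1}=TW_i+C_i\), the first two terms in~\eqref{eq:E} vanish. The
other two vanish by (a), because \(W_{i+2}=T^2W_i+TC_i+C_{i+1}\).

Given \(C_0\), the entries of \(W_0\) are independent and uniform. By (c),
the last row of \(W_1\) is then fixed, and its other entries are independent
and uniform. Both mutual informations in~\eqref{eq:L} are therefore zero,
and \(L=\ell\).

Given \((W_{i+1},C_i)\), the array \(W_i\) is uniform on a coset of
\(\ker T\). The part \(A_i\) meets every row, and \(B_i\) meets every row
except the first. By (b), the two terms of~\eqref{eq:D} equal \(1\) and
\(0\). The entropy vector \(h_\ell\) of the construction thus satisfies
\begin{equation}\label{eq:corners}
 E=0,\qquad D_0=D_1=D_2=1,\qquad
 (L,M)=\left(\ell,\binom{\ell+1}{2}\right).
\end{equation}

Let \(h_0\) be the zero vector. Let \(h_*\) be the entropy vector obtained
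when \(A_0=A_1=A_2\) is one uniform symbol and the other six variables are
constant. It has \(M=1\) and \(E=L=D_i=0\). These vectors will cover the
polygon
\begin{equation}\label{eq:P}
 \mathcal P=\left\{(x,y):\ x\ge0,\quad y\ge rx-\binom r2
                  \ \text{ for every integer }r\ge1\right\}.
\end{equation}
At the point in~\eqref{eq:corners}, the \(r\)-th constraint has slack
\begin{equation}\label{eq:slack}
 \binom{\ell+1}{2}-r\ell+\binom r2=\frac{(\ell-r)(\ell-r+1)}{2}.
\end{equation}
For integers \(\ell\ge0\), this is zero when \(\ell\in\{r-1,r\}\) and
positive otherwise. The lower boundary of \(\mathcal P\) therefore has slope
\(r\) on \([r-1,r]\), and its extreme points are exactly
\begin{equation}\label{eq:extreme}
 \operatorname{ext}\mathcal P
 =\left\{\left(\ell,\binom{\ell+1}{2}\right):\ \ell=0,1,2,\ldots\right\}.
\end{equation}
Given \((x,y)\in\mathcal P\), choose \(r\ge1\) with \(r-1\le x\le r\). The
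vector
\[
 (r-x)\,h_{r-1}+(x-r+1)\,h_r+\left(y-rx+\binom r2\right)h_*
\]
has nonnegative coefficients and satisfies \(E=0\), \(D_i\le1\), and
\((L,M)=(x,y)\). Hence, for every finite field,
\begin{equation}\label{eq:inner}
 \mathcal P\ \subseteq\ \mathcal R\bigl(\lin9(q)\bigr).
\end{equation}

\section{Main Theorem}\label{sec:main}
\begin{theorem}\label{thm:region}
For every integer \(r\ge1\), every point of \(\aent9\) satisfies
\begin{equation}\label{eq:main}
 rL\ \le\ M+\sum_{t=0}^{r-2}(r-1-t)\,D_t+3r(r-1)\,E .
\end{equation}
Consequently
\(\mathcal R(\lin9(q))=\mathcal R(\lin9)=\mathcal R(\aent9)=\mathcal P\)
for every prime power \(q\).
\end{theorem}

When \(E=0\) and every \(D_t\le1\), inequality~\eqref{eq:main} gives
\(M\ge rL-\binom r2\), the \(r\)-th constraint in~\eqref{eq:P}.
By~\eqref{eq:slack}, it holds with equality at \(h_{r-1}\) and \(h_r\).

To state the consequences, recall that an expansion of the ordered real
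field is \emph{o-minimal} if every subset of \(\mathbb R\) defined in it by
a first-order formula with real parameters is a finite union of points and
intervals. The real field itself is o-minimal, and its definable sets are
exactly the semialgebraic sets, by the Tarski--Seidenberg
theorem~\cite{bcr1998}. Wilkie~\cite{wilkie1996} proved that the real field
with the exponential function is also o-minimal.

\begin{corollary}\label{cor:main}
Let \(n\ge9\), and let \(K\) be \(\aent n\), \(\lin n\), or \(\lin n(q)\)
for a prime power \(q\). Neither \(K\) nor its dual cone is definable in any
o-minimal expansion of the real field. In particular, \(\aent n\) is not
semialgebraic, and no finite set of linear rank inequalities on \(n\)
variables implies all the others.
\end{corollary}
\begin{proof}
Let \(K'\) be the projection of \(K\) onto the coordinates that involve only
the first nine variables. Then \(K'\) is the corresponding nine-variable
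cone: deleting variables gives one inclusion, and adjoining constant
variables gives the other.

Suppose \(K\) is definable. Then so is \(K'\), and so is
\(\mathcal R(K')=\mathcal P\), since~\eqref{eq:R} uses only finitely many
linear conditions and a linear map. A point of the convex set \(\mathcal P\)
is extreme exactly when it is not the midpoint of two distinct points of
\(\mathcal P\), which is a first-order condition. By~\eqref{eq:extreme}, the
first coordinates of the extreme points form the set \(\{0,1,2,\ldots\}\).
This set is definable but is not a finite union of points and intervals, a
contradiction.

The closed convex cone \(K\) is the dual of its dual, so it would be
definable if its dual were. Finally, a finite generating set of linear rank
inequalities would make \(\lin n\) polyhedral, and hence semialgebraic.
\end{proof}

\paragraph{Remark (single-letter descriptions).}
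On a fixed finite alphabet, entropy is definable from the probabilities
using the exponential function. Consider a region specified by finitely many
polynomial conditions on the probabilities and entropies of finitely many
auxiliary variables with bounded alphabets. This region is definable in
Wilkie's structure. So are its closure and, by Carath\'eodory's theorem, its
convex and conic hulls. Corollary~\ref{cor:main} thus rules out every
single-letter description of \(\aent n\) of this kind for \(n\ge9\).

\section{Proof of Theorem~\ref{thm:region}}\label{sec:proof}
We prove~\eqref{eq:main} for an arbitrary joint distribution of the nine
variables, without assuming \(E=0\). This generality is needed because a
point of \(\aent9\) with \(E=0\) may be a limit of entropy vectors that all
have \(E>0\).

\subsection{Entropy Loss Under Conditioning}\label{subsec:loss}
For pairs \(X=(A,B)\) and \(X'=(A',B')\) and a random variable \(Z\), define
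\begin{align}
 G(X,X'\mid Z)
 &=H(X\mid Z)-H(X'\mid Z)-I(A;B\mid Z)-I(A';B'\mid Z)\label{eq:G1}\\
 &=2H(X\mid Z)-H(A\mid Z)-H(B\mid Z)-H(A'\mid Z)-H(B'\mid Z).\label{eq:G2}
\end{align}
In this notation, \(L=G(W_0,W_1\mid C_0)\). The first lemma limits how much
\(G\) can fall between consecutive transitions.

\begin{lemma}[Conditional loss bound]\label{lem:loss}
For any jointly distributed \(X=(A,B)\), \(X'=(A',B')\), \(X''=(A'',B'')\),
and \(Z\),
\begin{equation}\label{eq:loss}
\begin{aligned}
 G(X,X'\mid Z)-G(X',X''\mid Z)
 \le{}&H(A\mid B,X',Z)+H(B\mid A,X',Z)\\
 &+2H(X''\mid X',Z)+H(A''\mid A,Z)+H(B''\mid B,Z).
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
Every entropy in this proof is conditioned on \(Z\), which we omit from the
notation. By~\eqref{eq:G2}, the left side of~\eqref{eq:loss} equals
\begin{equation}\label{eq:difference}
 2\bigl[H(X)-H(X')\bigr]-\bigl[H(A)-H(A'')\bigr]-\bigl[H(B)-H(B'')\bigr].
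\end{equation}
The chain rule gives
\[
 H(X)-H(X')\le H(X\mid X')=H(A\mid X')+H(B\mid A,X').
\]
Since \(A''\) is part of \(X''\), we also have
\begin{align*}
 H(A\mid X')&\le H(A''\mid X')+H(A\mid A'')\\
            &\le H(X''\mid X')+H(A)-H(A'')+H(A''\mid A).
\end{align*}
Combining the two bounds yields
\[
 \bigl[H(X)-H(X')\bigr]-\bigl[H(A)-H(A'')\bigr]
 \le H(B\mid A,X')+H(X''\mid X')+H(A''\mid A).
\]
Exchange the roles of the two parts and add the resulting inequality to this
one. The left sides sum to~\eqref{eq:difference}, and the right sides sum to
the right side of~\eqref{eq:loss}.
\end{proof}

\subsection{Conditional Copies}\label{subsec:copies}
Applying Lemma~\ref{lem:loss} all the way around the original cycle would
require \(Z\) to contain \(C_0,C_1,C_2\). Together these inputs can reveal
the entire state, as they do in Section~\ref{subsec:inner}. We therefore
replace the cycle by a chain, drawing a new conditional copy of a variable
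each time it recurs~\cite{zhangyeung1998,dfz2011copy}. Any two consecutive
transitions keep their joint law, while the inputs of the whole chain reveal
little about its first state.

\begin{lemma}\label{lem:copy}
For every \(r\ge2\), there are jointly distributed pairs \(X_0,\ldots,X_r\)
and variables \(Y_0,\ldots,Y_{r-1}\) such that, for \(0\le t\le r-2\),
\begin{equation}\label{eq:window}
 (X_t,Y_t,X_{t+1},Y_{t+1},X_{t+2})
 \ \overset{d}{=}\ (W_t,C_t,W_{t+1},C_{t+1},W_{t+2}),
\end{equation}
and such that \(Y=(Y_0,\ldots,Y_{r-1})\) satisfies
\begin{equation}\label{eq:cost}
 I(X_0;Y\mid Y_0)\le(r-1)E .
\end{equation}
\end{lemma}
\begin{proof}
Draw \((X_0,Y_0,X_1)\) from the law of \((W_0,C_0,W_1)\). For
\(t=0,\ldots,r-2\), let
\[
 P_t=(X_0,Y_0,\ldots,X_t,Y_t,X_{t+1})
\]
collect the variables drawn so far. Given \(P_t\), draw
\((Y_{t+1},X_{t+2})\) from the kernel
\begin{equation}\label{eq:kernel}
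 p_{C_{t+1},W_{t+2}\mid W_t,C_t,W_{t+1}}
   (y_{t+1},x_{t+2}\mid x_t,y_t,x_{t+1}).
\end{equation}
Suppose \((X_t,Y_t,X_{t+1})\) has the law of \((W_t,C_t,W_{t+1})\), as it
does for \(t=0\). Then the kernel is evaluated only at conditioning values
of positive probability, and~\eqref{eq:window} holds at \(t\). The last
three components of~\eqref{eq:window} supply the same hypothesis at \(t+1\).
This proves~\eqref{eq:window} for all \(0\le t\le r-2\).

The kernel~\eqref{eq:kernel} depends on \(P_t\) only through its last three
components. Hence
\[
 I(Y_{t+1};P_t)=I(Y_{t+1};X_t,Y_t,X_{t+1})
               =I(C_{t+1};W_t,C_t,W_{t+1})\le E .
\]
Since \(P_t\) contains \(X_0,Y_0,\ldots,Y_t\), the chain rule gives
\[
 I(X_0;Y\mid Y_0)
 =\sum_{t=0}^{r-2}I(X_0;Y_{t+1}\mid Y_0,\ldots,Y_t)
 \le\sum_{t=0}^{r-2}I(P_t;Y_{t+1})\le(r-1)E .\qedhere
\]
\end{proof}

\subsection{Proof by Induction}
For \(r=1\), inequality~\eqref{eq:main} reads \(L\le M\) and follows
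directly from~\eqref{eq:M} and~\eqref{eq:L}. Fix \(r\ge2\), take the chain
from Lemma~\ref{lem:copy}, and put
\[
 G_t=G(X_t,X_{t+1}\mid Y),\qquad 0\le t\le r-1 .
\]
We show by induction on \(t\) that
\begin{equation}\label{eq:induct}
 G_t\ \ge\ L-2(r-1)E-\sum_{u=0}^{t-1}(D_u+2E).
\end{equation}

For \(t=0\), identity~\eqref{eq:window} gives \(G(X_0,X_1\mid Y_0)=L\).
Replace the conditioning variable \(Y_0\) by \(Y\) in~\eqref{eq:G2}. The
positive term falls by \(2I(X_0;Y\mid Y_0)\), and none of the four
subtracted entropies increases. By~\eqref{eq:cost},
\(G_0\ge L-2(r-1)E\).

Now assume~\eqref{eq:induct} at some \(t\le r-2\). Apply
Lemma~\ref{lem:loss} to \(X_t,X_{t+1},X_{t+2}\) with \(Z=Y\). The terms on
the right of~\eqref{eq:loss} are conditional entropies, so they can only
increase when we remove components of \(Y\). Keep only \(Y_t\) in the first
two terms, only \(Y_{t+1}\) in the third, and only \((Y_t,Y_{t+1})\) in the
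last two. Identity~\eqref{eq:window} then gives
\begin{align*}
 G_t-G_{t+1}
 &\le D_t+2H(W_{t+2}\mid W_{t+1},C_{t+1})\\
 &\qquad+H(A_{t+2}\mid A_t,C_t,C_{t+1})+H(B_{t+2}\mid B_t,C_t,C_{t+1})\\
 &\le D_t+2E ,
\end{align*}
because the three displayed entropies are distinct terms of~\eqref{eq:E}.
This proves~\eqref{eq:induct} at \(t+1\).

By~\eqref{eq:G1}, we have \(G_t\le H(X_t\mid Y)-H(X_{t+1}\mid Y)\). These
differences telescope, so
\[
 \sum_{t=0}^{r-1}G_t\ \le\ H(X_0\mid Y)-H(X_r\mid Y)\ \le\ M .
\]
Summing~\eqref{eq:induct} over \(0\le t\le r-1\) therefore yields
\[
 M\ \ge\ rL-2r(r-1)E-\sum_{u=0}^{r-2}(r-1-u)\,D_u-2\binom r2E ,
\]
which is~\eqref{eq:main}. The inequality is linear in the entropy vector, so
it extends to \(\aent9\). Setting \(E=0\) and using \(D_u\le1\) gives
\(\mathcal R(\aent9)\subseteq\mathcal P\). Together with~\eqref{eq:inner},
we obtain
\[
 \mathcal P\subseteq\mathcal R\bigl(\lin9(q)\bigr)
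 \subseteq\mathcal R\bigl(\lin9\bigr)
 \subseteq\mathcal R\bigl(\aent9\bigr)\subseteq\mathcal P ,
\]
and Theorem~\ref{thm:region} follows.

\section{Conclusion}\label{sec:conc}
For nine or more variables, neither the almost-entropic region nor the
linear rank cone has a finite description by polynomial inequalities, or by
first-order formulas with exponentials and logarithms. A single polygon
witnesses both statements. Triangular arrays attain its corners, and a chain
of conditional copies shows that no distribution crosses its edges.

The argument does not decide whether \(\aent n\) is semialgebraic for
\(4\le n\le8\), or whether \(\lin n\) is polyhedral for \(6\le n\le8\).
Since \(\lin4\) and \(\lin5\) are polyhedral, a proof along these lines for
four or five variables would need nonlinear random variables at the corners.

\section*{AI Assistance Disclosure}\label{sec:ai}
The AI model Claude selected the problem, found the construction and the
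converse, and wrote this manuscript, starting from~\cite{tian2026}. The
proofs have not been checked by a human referee or a proof assistant. The
account of earlier work reflects the model's knowledge of the literature and
may omit very recent results.

\end{document}
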